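# Minimal connected dominating sets can be enumerated in incremental quasi-polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the $N$ minimal connected dominating sets of any $n$-vertex graph can be listed in time $n^{O(\log N)}$, and the first $i$ of them in time $n^{O(\log i)}$. The best previous bound for general graphs was $O(1.9896^n)$. Under the Exponential Time Hypothesis (ETH), quasi-polynomial time cannot be improved to polynomial time. When all solutions have at most $2^{(\log n)^c}$ vertices, for a constant $0<c<1/2$, we obtain the ETH-optimal bound $L^{O(\sqrt{\log L/\log\log L})}$, where $L=n+N$. The algorithms also list minimal induced Steiner subgraphs and minimal group Steiner trees. For every fixed number of terminals or groups we obtain polynomial delay.

## 1. Introduction

A *connected dominating set* (CDS) of a graph is a set that induces a connected subgraph and meets every closed neighbourhood. "Minimal" always means inclusion-minimal. Logarithms are binary, and in asymptotic bounds they are taken to be at least 1.

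### Previous results

Minimal dominating sets and minimal total dominating sets are the minimal transversals of explicit hypergraphs. They can therefore be listed in output-quasi-polynomial time by hypergraph dualization [1].

Kanté, Limouzy, Mary and Nourine [2] initiated the output-sensitive study of minimal CDSs. They showed that these are the minimal transversals of the minimal separators, but there may be exponentially many separators. The complexity of the problem has remained open. As recorded by Castelo, Defrain and Gomes [4], it was conjectured at the 2015 Lorentz workshop [3] to be intractable.

To my knowledge, the best previous results are the following.

- **General graphs.** Abu-Khzam, Fernau, Gras, Liedloff and Mann [5] obtained time $O(1.9896^n)$, improving on Lokshtanov, Pilipczuk and Saurabh [6]. No output-quasi-polynomial algorithm was known.
- **Special classes.** Polynomial delay is known for bounded degree [7], and incremental polynomial time for chordal bipartite graphs [4]. With polynomially many minimal $a$–$b$ separators, the problem reduces to dualization [2, 4].
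- **Lower bound.** Kobayashi, Kurita and Wasa [8] proved that, under ETH, dualization has no $L^{o(\sqrt{\log L/\log\log L})}$ algorithm, where $L$ is the input plus output size. This excludes output-polynomial enumeration of minimal CDSs. Elbassioni, Gajjala and Ray [9] matched the bound for explicit hypergraphs.
- **Related problems.** Minimal connected vertex covers can be listed in output-quasi-polynomial time [7]. Listing minimal induced Steiner subgraphs [10] or minimal group Steiner trees [11] is at least as hard as dualization. The former can be done with polynomial delay for three terminals [10] and in claw-free graphs [11].

### New results

Let $G$ be a graph on $n\ge2$ vertices, with *groups* $Q_1,\dots,Q_m\subseteq V(G)$, where $m\ge1$. A *connected transversal* is a vertex set that induces a connected subgraph and meets every group. Let $N$ be the number of minimal connected transversals.

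Taking the closed neighbourhoods as groups gives CDSs. Singleton groups give induced Steiner subgraphs, and taking the edges as groups gives connected vertex covers. Minimal group Steiner trees are obtained by subdividing every edge, because a minimal connected transversal that contains a subdivision vertex contains both its neighbours.

**Theorem 1.**

(a) Given any $s$ minimal connected transversals, one can find another, or decide that there is none, in time $(nm)^{O(\log s)}$.

(b) They can also be listed in space polynomial in $n+m$, with the first $i$ produced in time $(nmi)^{O(\log i)}$ and with total time $(nm(N+1))^{O(\log N)}$.

In particular, the minimal CDSs of every graph can be listed in time $n^{O(\log N)}$. Deciding whether a given list of them is complete is not coNP-hard, unless all of NP has quasi-polynomial algorithms.

**Theorem 2.** Fix $0<\gamma<1/2$. Let $L=n+m+N$, and let $w$ be the largest size of a minimal connected transversal. All of them can be listed in time
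$$L^{O\left(\sqrt{\log L/\log\log L}\;+\;(\log L)^\gamma\log w\right)}.$$

**Corollary 3.** Fix $0<c<1/2$. On graphs whose minimal CDSs all have at most $2^{(\log n)^c}$ vertices, these sets can be listed in time $L^{O(\sqrt{\log L/\log\log L})}$, where $L=n+N$. Under ETH, $O$ cannot be replaced by $o$.

**Theorem 4.** For every fixed $m$, minimal connected transversals can be listed with delay and space $n^{m+O(1)}$.

All the algorithms are deterministic. For unrestricted solution sizes, a gap remains between the exponents $\sqrt{\log L/\log\log L}$ and $\log L$. I do not obtain a polynomial reduction to dualization.

### The idea and its sources

Our method resembles the algorithm of Castelo, Chalopin, Defrain and Vilmin for maximal irredundant sets [12, Section 3.1]. They follow an elimination ordering, along which only a bounded number of *private edges* must be guessed at each step. They enforce each guess by deleting the other vertices of the edge. (Certifying vertices by private edges is classical; see [13].) Their ordering exists because the input graph is strongly orderable.

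We use private edges in the exponentially large hypergraph of separators. The input graph needs no special ordering, because *each solution supplies its own*: eliminate its vertices from farthest to nearest. The next vertex then always has a private separator among only $m$ computable candidates.

We combine this with three known tools:

- frequency-based splitting, as in Fredman and Khachiyan [1] and Boros and Makino [14];
- a scan with forced decisions, completed by listed sets, as in Elbassioni, Gajjala and Ray [9];
- the method of Durand and Strozecki [15] for enumerating a union.

Everything needed for the upper bounds is proved below.

## 2. Private separators

We write $X+v$ for $X\cup\{v\}$ and $X-v$ for $X\setminus\{v\}$.

A *rooted instance* consists of a digraph on a linearly ordered set $V$, a set of sources $\Sigma\subseteq V$, and groups $Q_1,\dots,Q_m\subsete V$. We use the following terms.

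- A *$j$-path* is a directed path from $\Sigma$ to $Q_j$, possibly a single vertex.
- A set is *feasible* if it contains a $j$-path for every $j$. Supersets of feasible sets are feasible.
- A *solution* is a minimal feasible set. Greedy deletion finds a solution $g(W)$ inside any feasible set $W$ in polynomial time.
- A vertex is *reachable in $X$* if a path inside $X$ leads to it from $\Sigma$. Its *distance in $X$* is the length of a shortest such path.
- A set is *rooted* if all its vertices are reachable in it. The empty set is rooted.
- A vertex $v$ is *essential* in a feasible set $X$ if $X-v$ is infeasible.

Essential vertices are reachable, so every solution is rooted.

**Lemma 5.** For $r\in Q_j$, delete $Q_j-r$ from $G$ and from all groups, replace each edge by two opposite arcs, and let $\Sigma=\{r\}$. The solutions of this rooted instance are exactly the minimal connected transversals $X$ with $X\cap Q_j=\{r\}$. Every minimal connected transversal arises from some pair $(j,r)$.

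*Proof.* A connected transversal that avoids $Q_j-r$ contains $r$, so it is feasible. Conversely, the component of $r$ in a feasible set is a connected transversal. These two families therefore have the same minimal members.

Let $X$ be a minimal connected transversal, and choose $r\in X$ such that $X-r$ is connected or empty. By minimality, $X-r$ misses some $Q_j$. Hence $X\cap Q_j=\{r\}$. ∎

From now on we work with a rooted instance. For $I\subseteq V$, define
$$Z_j(I)=\{v\in V\setminus I:\ I+v\text{ contains a directed path from }v\text{ to }Q_j\}.$$
This set is computable in polynomial time. For $v\in X$, let $B_X(v)$ be the set of vertices of $X-v$ that are not reachable in $X-v$.

**Lemma 6 (private separators).** Let $X$ be rooted and feasible, and let $v\in X$.

(a) Every vertex of $B_X(v)$ has larger distance in $X$ than $v$. Every rooted subset of $X-v$ is disjoint from $B_X(v)$.

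(b) Suppose that $X-v$ contains no $j$-path and that $B_X(v)\subseteq I\subseteq X-v$. Then $Z_j(I)$ meets every feasible set, and $Z_j(I)\cap X=\{v\}$.

*Proof.* (a) Every path in $X$ from $\Sigma$ to a vertex of $B_X(v)$ passes through $v$. Both statements follow.

(b) A $j$-path cannot lie inside $I$, and its last vertex outside $I$ belongs to $Z_j(I)$. So $Z_j(I)$ meets every feasible set, including $X$.

Suppose $u\in Z_j(I)\cap X$ and $u\ne v$. As $u\notin I$, we have $u\notin B_X(v)$, so $u$ is reachable in $X-v$. There is also a path from $u$ to $Q_j$ inside $I+u\subseteq X-v$. Thus $X-v$ contains a $j$-path, a contradiction. ∎

Let $\mathcal F$ be a family of $s$ known solutions. A *gap* is a feasible set that contains no member of $\mathcal F$. Every solution outside $\mathcal F$ is a gap. Every feasible subset of a gap is a gap, so a gap $W$ yields a new solution $g(W)$. Whether a given set is a gap can be tested in polynomial time.

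## 3. Proof of Theorem 1

Suppose that $s\ge1$ and that all members of $\mathcal F$ lie in a set $W$. Let $I$ be the set of vertices that belong to more than $s/2$ members. Consider the following at most $nm+1$ subsets of $W$:

1. the set $I$;
2. the sets $W-u$, for $u\in I$;
3. the sets $W\setminus(Z_j(I)-v)$, for $1\le j\le m$ and $v\in W\setminus I$.

Call such a subset a *branch* if it contains at most $s/2$ members of $\mathcal F$.

**Lemma 7 (halving).** Every solution $X\subseteq W$ with $X\notin\mathcal F$ lies in a branch.

*Proof.* If some $u\in I$ is not in $X$, then $W-u$ is a branch containing $X$. If $X=I$, then $I$ contains no member of $\mathcal F$ and is a branch.

Otherwise $I\subsetneq X$. Choose $v\in X\setminus I$ of largest distance in $X$. Lemma 6(a) gives $B_X(v)\subseteq I$. Since $X$ is minimal, $X-v$ contains no $j$-path for some $j$.

Put $W'=W\setminus(Z_j(I)-v)$. By Lemma 6(b), we have $X\subseteq W'$, and every feasible subset of $W'$ contains $v$. Since $v\notin I$, at most $s/2$ members of $\mathcal F$ contain $v$. So $W'$ is a branch. ∎

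### Part (a)

To find a gap, start with $W=V$ and proceed as follows.

1. If $W$ is infeasible, fail.
2. Discard the members of $\mathcal F$ that are not contained in $W$. If none remains, return $W$.
3. Otherwise, recurse on each branch.

Any returned set is a gap. By Lemma 7 and induction, a set is returned whenever a new solution exists. The recursion has depth at most $\lfloor\log s\rfloor+1$ and branching at most $nm+1$. It therefore takes time $(nm)^{O(\log s)}$.

For connected transversals, run this procedure on each of the at most $nm$ instances of Lemma 5. For the pair $(j,r)$, let $\mathcal F$ consist of the given sets $X$ with $X\cap Q_j=\{r\}$. ∎

### Part (b)

Let $s_0=1$ and $s_{d+1}=s_d+\lceil s_d/2\rceil$. Let $N(W)$ be the number of solutions inside $W$. We define a list $\Lambda_d(W)$ of exactly $\min(s_d,N(W))$ distinct solutions inside $W$.

The list $\Lambda_0(W)$ consists of $g(W)$ if $W$ is feasible, and is empty otherwise. If $\Lambda_d(W)$ has fewer than $s_d$ entries, let $\Lambda_{d+1}(W)=\Lambda_d(W)$. Otherwise let $W_1,\dots,W_b$ be the branches for $\mathcal F=\Lambda_d(W)$. To form $\Lambda_{d+1}(W)$, concatenate
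$$\Lambda_d(W),\ \Lambda_d(W_1),\ \dots,\ \Lambda_d(W_b),$$
remove repetitions, and keep at most the first $s_{d+1}$ entries.

This list has the required length. If some $\Lambda_d(W_a)$ has $s_d$ entries, at least $\lceil s_d/2\rceil$ of them lie outside $\mathcal F$. Otherwise each $\Lambda_d(W_a)$ contains every solution inside $W_a$. By Lemma 7, the concatenation then contains every solution inside $W$.

We generate the lists without storing them. Two passes over $\Lambda_d(W)$ determine $I$ and the branches. To test whether an entry is a repetition, regenerate the preceding lists. The time $t_d$ needed to generate a list at level $d$ therefore satisfies
$$t_{d+1}\le(nms_d)^{O(1)}\,t_d .$$

A generator suspended at an output holds polynomially many bits and at most one suspended generator of the level below. A running generator holds, in addition, at most one running generator of the level below. So level $d$ uses space polynomial in $n+m+d$.

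Now generate $\Lambda_0(V),\Lambda_1(V),\dots$ in turn. Each list is a prefix of the next, so we print only the additional entries. We stop when $\Lambda_d(V)$ has fewer than $s_d$ entries. This happens at a level $d=O(\log N(V))=O(n)$. The $i$-th solution appears at a level with $d=O(\log i)$ and $s_d=O(i)$, hence within time $(nmi)^{O(\log i)}$.

For connected transversals, process the instances of Lemma 5 consecutively. Print $X$ only for the first pair $(j,r)$ with $X\cap Q_j=\{r\}$. Every suppressed set has already been printed. Thus, up to the $i$-th output, each instance generates at most $i$ sets, and the stated bounds follow. ∎

## 4. Proof of Theorem 2

Let $\mathcal F$ consist of $s\ge1$ solutions, each of size at most $w$. We construct a small family of candidate sets that includes a gap whenever one exists.

Fix $0<\varepsilon,\theta\le1/2$, to be chosen later. Let $p,q,d$ be the least positive integers such that
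$$(1-\varepsilon)^p\,pw<1,\qquad \varepsilon^q\,(w/\theta+1)<1,\qquad \theta^d s<1.\tag{1}$$
Put $M=n+m+s+2$.

For sets $T,U\subseteq V$, let $\mathcal C(T,U)$ be the family of gaps $X$ with $T\subseteq X\subseteq T\cup U$. Let $\Gamma(T)$ consist of $\Sigma$ and all out-neighbours of vertices of $T$. The set $T$ occurs only in the analysis. The algorithm never guesses it.

### 4.1 Guessing a gap outside $T$

**Lemma 8.** Colour each pair in $A\times S$ red or blue. Suppose that $(1-\varepsilon)^p|S|<1$ and $\varepsilon^q|A|<1$. Then one of the following holds.

- There are at most $p$ elements of $A$ such that each $v\in S$ forms a red pair with one of them.
- There are at most $q$ elements of $S$ such that each $a\in A$ forms a blue pair with one of them.

*Proof.* Suppose that for every nonempty $S'\subseteq S$, some $a\in A$ is red to at least $\varepsilon|S'|$ elements of $S'$. Then greedy covering gives the first outcome.

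Otherwise, fix a nonempty $S'$ for which this fails. By averaging, for every nonempty $A'\subseteq A$, some $v\in S'$ is red to fewer than $\varepsilon|A'|$ elements of $A'$. Greedy covering gives the second outcome. ∎

**Lemma 9.** Given $R\subseteq U$ with $|U|\le w/\theta+1$, one can compute in time $M^{O(p+q)}$ a family $\mathcal K(U,R)$ with the following property. Let $T$ be any rooted set such that

- $\mathcal C(T,U)\neq\emptyset$;
- $R\subseteq\Gamma(T)$;
- $(X\setminus T)\cap\Gamma(T)\subseteq R$ for all $X\in\mathcal C(T,U)$.

Then $T\cup K$ is a rooted member of $\mathcal C(T,U)$ for some $K\in\mathcal K(U,R)$.

*Proof.* **The family.** A *patch* is a union of at most $p$ sets of the form $F-a$, with $a\in F\in\mathcal F$. A *barrier* is a union of at most $q$ sets of the form $Z_j(I-v)$, all using the same patch $I$. Empty unions are allowed. There are $M^{O(p+q)}$ patches and barriers.

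A *scan* starts with $P=A=\emptyset$. At each step it takes the least vertex of $U\setminus(P\cup A)$ that lies in $R$ or has an in-neighbour in $P$. It either accepts this vertex into $P$ or rejects it into $A$. It stops when there is no such vertex. A scan is *guided by* a set $O$ if it rejects a vertex exactly when that vertex lies in $O$.

Let $\mathcal K(U,R)$ consist of all sets $P\cup E\cup I$, where $P$ is the accepted set at some time in a scan guided by a barrier, $|E|\le1$, and $I$ is a patch. This family is computable in the stated time.

**A reference scan.** Fix $T$ and write $\mathcal C=\mathcal C(T,U)$. Consider the scan that accepts $x$ exactly when some member of $\mathcal C$ contains $P+x$. Let $(P_\tau,A_\tau)$ be its state after $\tau$ steps. At every time:

- $T\cup P_\tau$ is rooted;
- some member of $\mathcal C$ contains $P_\tau$;
- no member of $\mathcal C$ contains $P_\tau+a$ for any $a\in A_\tau$.

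We claim that $T\cup P\in\mathcal C$ at the final state $(P,A)$. Take $X\in\mathcal C$ containing $P$. Suppose a path in $X$ starting in $\Sigma$ has a first vertex $x$ outside $T\cup P$. Then $x\in U\setminus(P\cup A)$. Moreover, $x$ has an in-neighbour in $P$, or it lies in $\Gamma(T)$ and hence in $R$. So the scan could not have stopped. Therefore $T\cup P$ is a feasible subset of $X$, which proves the claim.

Call $\tau$ *simple* if some barrier contains $A_\tau$ and avoids $P_\tau$. The scan guided by that barrier reproduces the first $\tau$ steps of the reference scan. Time $0$ is simple. If the final time is simple, the claim finishes the proof.

Otherwise let $\tau$ be the first time that is not simple. Then $P_{\tau-1}$ comes from a guided scan, and $P_\tau=P_{\tau-1}\cup E$ with $|E|\le1$. It remains to find a patch $I$ for which $T\cup P_\tau\cup I$ is a rooted member of $\mathcal C$.

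**Finding the patch.** Choose a minimal $X\in\mathcal C$ containing $P_\tau$. Every vertex of $X\setminus(T\cup P_\tau)$ is essential in $X$, so $X$ is rooted. List these vertices as $v_1,\dots,v_\ell$ by non-increasing distance in $X$. By Lemma 6(a),
$$B_X(v_i)\subseteq\{v_1,\dots,v_{i-1}\}.\tag{2}$$

For each $a\in A_\tau$, the set $X+a$ is feasible and lies between $T$ and $T\cup U$, but it is not in $\mathcal C$. So it contains some $F_a\in\mathcal F$. Since $X$ is a gap, $a\in F_a$ and $F_a-a\subseteq X$.

Let $h\le\ell$ be largest such that some patch $I\subseteq X$ contains $v_1,\dots,v_h$. If $h=\ell$, then $X=T\cup P_\tau\cup I$, as required.

Suppose $h<\ell$, and put $S=\{v_1,\dots,v_{h+1}\}$. Then $|S|\le|I|+1\le p(w-1)+1\le pw$. By (2) and Lemma 6(b), each $v\in S$ has a set $Z^v=Z_{j_v}(I-v)$ that meets every feasible set and satisfies $Z^v\cap X=\{v\}$. In particular, $Z^v$ meets $F_a\subseteq X+a$. Hence
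$$v\in F_a\quad\text{or}\quad a\in Z^v\qquad\text{for all }a\in A_\tau,\ v\in S.$$

Colour $(a,v)$ red if $v\in F_a$, and blue otherwise. Lemma 8 applies by (1), since $A_\tau\subseteq U$.

In the first outcome, at most $p$ sets $F_a-a$ cover $S$. Their union is a patch inside $X$, contradicting the choice of $h$.

In the second outcome, at most $q$ sets $Z^v$ cover $A_\tau$. Each avoids $P_\tau$, because $P_\tau\subseteq X-v$. So $\tau$ is simple, again a contradiction. ∎

### 4.2 Finding a small universe

For $J\subseteq V$, let $\mathcal F(J)=\{F\in\mathcal F:J\subseteq F\}$. Call $J$ *admissible* if $|J|\le d$ and $\mathcal F(J)\neq\emptyset$. For admissible $J$, put
$$Y(J)=\{v:\ |\mathcal F(J+v)|\ge\theta\,|\mathcal F(J)|\}.$$
Then $J\subseteq Y(J)$, and counting incidences gives $|Y(J)|\le w/\theta$.

Define a family $\mathcal U$ as follows. Start from $Y(J_0)$, with $J_0$ admissible, and add at most one vertex. Then choose a sequence $b_1,\dots,b_i$, with $0\le i\le d$, whose proper prefixes are admissible. For $l=1,\dots,i$, keep only the vertices $u$ such that
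$$u\in Y(\{b_1,\dots,b_{l-1}\})\quad\text{or}\quad u\ge b_l.$$
The family $\mathcal U$ of resulting sets is computable in time $M^{O(d)}$. Its members have size at most $w/\theta+1$.

**Lemma 10.** If a gap exists, then some $U\in\mathcal U$ satisfies one of the following.

(i) $U$ contains a gap.

(ii) There are a rooted set $T$ and a set $J\subseteq U\setminus T$ such that $|J|\le d$, $\mathcal F(J)=\emptyset$, the family $\mathcal C(T,U)$ is nonempty, and every member of $\mathcal C(T,U)$ contains $J$.

*Proof.* Choose a rooted set $T_0$ of minimum size such that $\mathcal C(T_0,Y(J_0))\ne\emptyset$ for some admissible $J_0$. Such a set exists: any new solution qualifies, with $J_0=\emptyset$. If $T_0=\emptyset$, then (i) holds with $U=Y(J_0)$.

Otherwise let $v$ have largest distance in $T_0$. The set $T=T_0-v$ is rooted. Start with $U=Y(J_0)+v$ and $J=\emptyset$. We maintain these invariants:

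- $\mathcal C(T,U)$ is nonempty, and all its members contain $J$;
- $J\cap T=\emptyset$;
- $|\mathcal F(J)|\le\theta^{|J|}s$.

If $\mathcal F(J)=\emptyset$, we have (ii). Otherwise $|J|<d$ by (1), so $J$ is admissible. By the minimality of $T_0$, no member of $\mathcal C(T,U)$ lies inside $T\cup Y(J)$. We can therefore define
$$b=\max_{X\in\mathcal C(T,U)}\ \min\bigl(X\setminus(T\cup Y(J))\bigr),\qquad U'=\{u\in U:\ u\in Y(J)\text{ or }u\ge b\}.$$

A set $X$ attaining the maximum belongs to $\mathcal C(T,U')$. For any $X\in\mathcal C(T,U')$, the inner minimum is at least $b$ by the definition of $U'$, and at most $b$ by the definition of $b$. So $b\in X$.

Also $b\notin T\cup Y(J)$. Hence $b\notin J$ and $|\mathcal F(J+b)|<\theta|\mathcal F(J)|$. Replacing $(U,J)$ by $(U',J+b)$ preserves the invariants. After at most $d$ steps we reach (ii), with $U\in\mathcal U$. ∎

### 4.3 The algorithm

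For every $U\in\mathcal U$, test whether any of the following sets is a gap:

1. the members of $\mathcal K(U,\Sigma\cap U)$;
2. the sets
$$W=V\setminus\bigcup_{b\in J}\bigl(Z_{j_b}(K-b)-b\bigr),\tag{3}$$
over all $R\subseteq J\subseteq U$ with $|J|\le d$, all $K\in\mathcal K(U,R)$, and all choices of indices $(j_b)_{b\in J}$.

This takes time $M^{O(p+q+d)}$.

**Correctness.** Suppose a gap exists. In case (i) of Lemma 10, apply Lemma 9 with $T=\emptyset$ and $R=\Sigma\cap U$. It gives a gap of the first kind.

In case (ii), each $b\in J$ is essential in each $X\in\mathcal C(T,U)$. Otherwise $X-b$ would be a member of this family that does not contain $J$.

Choose a maximal rooted set $T^*$ such that
$$T\subseteq T^*\subseteq(T\cup U)\setminus J\qquad\text{and}\qquad\mathcal C(T^*,U)\ne\emptyset.$$
Note that $\mathcal C(T^*,U)\subseteq\mathcal C(T,U)$. Put $R=J\cap\Gamma(T^*)$. If $X\in\mathcal C(T^*,U)$ and $x\in(X\setminus T^*)\cap\Gamma(T^*)$, then $x\in J$, since otherwise $T^*+x$ would contradict maximality.

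Lemma 9 therefore gives $K\in\mathcal K(U,R)$ such that $X=T^*\cup K$ is a rooted member of $\mathcal C(T^*,U)$. For each $b\in J$, choose $j_b$ such that $X-b$ contains no $j_b$-path. Since $T^*$ is a rooted subset of $X-b$, Lemma 6(a) gives
$$B_X(b)\subseteq K-b\subseteq X-b.$$

By Lemma 6(b), the set $W$ in (3) contains $X$, and every feasible subset of $W$ contains $J$. As $\mathcal F(J)=\emptyset$, the set $W$ is a gap.

**Parameters.** Let $\lambda=\log M$, and take
$$\varepsilon=1/\lceil\lambda^\gamma\rceil,\qquad\theta=2^{-\lceil\sqrt{\lambda\log\lambda}\,\rceil}.$$
Then (1) gives
$$p=O\bigl(\lambda^\gamma(\log w+\log\lambda)\bigr),\qquad q=O\bigl(\log w+\sqrt{\lambda/\log\lambda}\bigr),\qquad d=O\bigl(\sqrt{\lambda/\log\lambda}\bigr).$$
Since $\gamma<1/2$, we get $p+q+d=O\bigl(\sqrt{\lambda/\log\lambda}+\lambda^\gamma\log w\bigr)$.

For each instance of Lemma 5 in which $V$ is feasible, start with $g(V)$ and add new solutions until no gap remains. There are at most $nmN$ calls to the algorithm, each with $M\le L+2$. Finally, remove duplicates across instances. This proves Theorem 2. ∎

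## 5. Proof of Corollary 3

The upper bound is Theorem 2 with $m=n$ and $\gamma<1/2-c$.

For the lower bound we use the following result of Kobayashi, Kurita and Wasa [8, Theorem 1 and Section 2.2]. From a 3CNF formula with $r$ variables ($r$ sufficiently large), one can construct in time $2^{O(r^{2/3}(\log r)^{1/3})}$ a hypergraph $\mathcal H$ and a list $\mathcal L$ of minimal transversals of $\mathcal H$. The list is incomplete exactly when the formula is satisfiable. Their Section 2.2 also shows that every minimal transversal has size at most the number of variable blocks in the construction, hence at most $r$.

Apply the standard split-graph construction [2]. Make $V(\mathcal H)$ a clique. For each hyperedge, add at least two new vertices adjacent exactly to the vertices of that hyperedge. Add enough copies that the graph has $n\ge2^{\sqrt r}$ vertices.

A new vertex does not dominate its copy, so it is not a CDS by itself. Its neighbourhood is contained in the clique, so it can be removed from any larger CDS. Thus the minimal CDSs are exactly the minimal transversals of $\mathcal H$. They have size at most $r\le(\log n)^2\le2^{(\log n)^c}$ for large $r$.

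Suppose there were an algorithm with the smaller exponent. Run it for the time its bound allows when $L=n+|\mathcal L|$. This time is $2^{o(r)}$. The list $\mathcal L$ is complete exactly when the algorithm stops within this time and outputs precisely $\mathcal L$. This decides satisfiability in time $2^{o(r)}$, contradicting ETH. ∎

## 6. Proof of Theorem 4

Consider a rooted instance in which $V$ is feasible. A *schedule* is a non-decreasing sequence $\sigma=(j_1,\dots,j_\ell)$ in $\{1,\dots,m\}$ with $\ell\le n$. There are at most $(n+1)^m$ schedules.

**A search tree for each schedule.** The nodes are pairs $(I,W)$, and the root is $(\emptyset,V)$. Nodes at depth $\ell$ have no children.

At a node of depth $i<\ell$, put $j=j_{i+1}$. If $I$ contains a $j$-path, the node has no children. Otherwise, for each $v\in Z_j(I)\cap W$ such that $W'=W\setminus(Z_j(I)-v)$ is feasible, it has the child $(I+v,W')$.

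When $I$ contains no $j$-path, $Z_j(I)$ meets every feasible set, as in the proof of Lemma 6(b). So every feasible subset of $W'$ meets $Z_j(I)$ exactly in $v$. This has two consequences:

- at every node $(I,W)$, all feasible subsets of $W$ contain $I$;
- the sets $W'$ of distinct children have no feasible subset in common.

Hence the solutions $g(W)$ at the leaves are pairwise distinct. Let $\mathcal S_\sigma$ be the set of these solutions. Depth-first search lists $\mathcal S_\sigma$ with polynomial delay and space.

Membership of a solution $X$ in $\mathcal S_\sigma$ can also be tested in polynomial time. Repeatedly descend to the unique child with $X\subseteq W'$, if there is one. Accept if this reaches a leaf with $g(W)=X$.

**Every solution belongs to some $\mathcal S_\sigma$.** Let $X$ be a solution. For $v\in X$, let $j(v)$ be the largest $j$ such that $X-v$ contains no $j$-path. Order $X$ as $v_1,\dots,v_\ell$ by non-decreasing $j(v)$, breaking ties by non-increasing distance in $X$.

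Suppose $u\in B_X(v)$. Every $j(u)$-path in $X$ contains $u$, and therefore contains $v$. So $j(u)\le j(v)$. By Lemma 6(a), $u$ precedes $v$ in the order.

Lemma 6(b) thus applies to each $v_i$, with $I=\{v_1,\dots,v_{i-1}\}$ and $j=j(v_i)$. The tree of the schedule $(j(v_1),\dots,j(v_\ell))$ therefore has a leaf $(X,W)$. At that leaf $g(W)\supseteq X$, so $g(W)=X$.

**Enumerating the union.** Taking all schedules in all instances of Lemma 5 gives families $\mathcal S_1,\dots,\mathcal S_b$, with $b\le nm(n+1)^m$. Their union is the set of minimal connected transversals. We list it by the method of [15].

To get the next member of $\mathcal S_1\cup\dots\cup\mathcal S_i$, recursively request the next member $X$ of $\mathcal S_1\cup\dots\cup\mathcal S_{i-1}$. If $X$ exists and is not in $\mathcal S_i$, return it. Otherwise return the next member of $\mathcal S_i$, or report the end if there is none.

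While the recursive enumeration lasts, each request to $\mathcal S_i$ is caused by a different member of $\mathcal S_i$. So that list cannot run out early, and every member of the union is returned exactly once.

Each output needs at most $b$ membership tests and $b$ enumeration steps. For fixed $m$, the delay and space are $n^{m+O(1)}$. ∎

## References

1. M. L. Fredman and L. Khachiyan. On the complexity of dualization of monotone disjunctive normal forms. *J. Algorithms* 21 (1996), 618–628.
2. M. M. Kanté, V. Limouzy, A. Mary and L. Nourine. On the enumeration of minimal dominating sets and related notions. *SIAM J. Discrete Math.* 28 (2014), 1916–1929.
3. H. L. Bodlaender, E. Boros, P. Heggernes and D. Kratsch. Open problems of the Lorentz workshop "Enumeration Algorithms using Structure". Technical Report UU-CS-2015-016, Utrecht University, 2015.
4. E. Castelo, O. Defrain and G. C. M. Gomes. Enumerating minimal dominating sets and variants in chordal bipartite graphs. WADS 2025. arXiv:2502.14611.
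5. F. N. Abu-Khzam, H. Fernau, B. Gras, M. Liedloff and K. Mann. Enumerating minimal connected dominating sets. ESA 2022. arXiv:2205.00086.
6. D. Lokshtanov, M. Pilipczuk and S. Saurabh. Below all subsets for minimal connected dominating set. arXiv:1611.00840.
7. Y. Kobayashi, K. Kurita, K. Mann, Y. Matsui and H. Ono. Enumerating minimal vertex covers and dominating sets with capacity and/or connectivity constraints. *Algorithms* 18 (2025), 112.
8. Y. Kobayashi, K. Kurita and K. Wasa. An ETH-based quasipolynomial lower bound for Dualization. arXiv:2610.11473, 2026.
9. K. Elbassioni, R. Gajjala and S. Ray. Monotone Boolean duality testing in $N^{O(\sqrt{\log N/\log\log N})}$ time. arXiv:2612.11633, 2026.
10. A. Conte, R. Grossi, M. M. Kanté, A. Marino, T. Uno and K. Wasa. Listing induced Steiner subgraphs as a compact way to discover Steiner trees in graphs. MFCS 2019, 73:1–73:14.
11. Y. Kobayashi, K. Kurita and K. Wasa. Linear-delay enumeration for minimal Steiner problems. PODS 2022. arXiv:2010.11462.
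12. E. Castelo, J. Chalopin, O. Defrain and S. Vilmin. Generating minimal redundant and maximal irredundant sets in incidence graphs. arXiv:2602.18362, 2026.
13. E. Boros, V. Gurvich and P. L. Hammer. Dual subimplicants of positive Boolean functions. *Optim. Methods Softw.* 10 (1998), 147–156.
14. E. Boros and K. Makino. A fast and simple parallel algorithm for the monotone duality problem. ICALP 2009.
15. A. Durand and Y. Strozecki. Enumeration complexity of logical query problems with second-order variables. CSL 2011.
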